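# Gravity-driven solitary waves for the free boundary Navier–Stokes equations in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solitary traveling waves for the free boundary incompressible Navier–Stokes equations with gravity as the only external force. Every sufficiently thin film with surface tension on a vertical wall carries a three-dimensional solitary wave that decays in all directions along the wall. Such waves also exist on nearly vertical walls. In two dimensions we show that solitary waves bifurcate from the flat film at the critical Reynolds number, for every inclination and all but finitely many values of the surface tension. In each case we determine the speed, amplitude and shape to leading order.

## 1. Introduction

### 1.1. The problem

A liquid with density $\rho$, viscosity $\mu$ and surface tension $T$ flows under gravity $\mathfrak g$ down a plane at angle $\theta\in(0,\pi/2]$ to the horizontal. Let $d\in\{1,2\}$ and $n=d+1$. We use coordinates $(x,y)\in\mathbb R^d\times\mathbb R$, with $x_1$ pointing downhill and $y$ normal to the plane, and write vectors as $v=(v_\parallel,v_n)$.

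The units of length, velocity and stress are the film thickness $h_0$ at infinity, $U_0=\rho\mathfrak g h_0^2\sin\theta/2\mu$, and $\mu U_0/h_0$. The dimensionless parameters are

$$R=\frac{\rho U_0h_0}{\mu},\qquad \sigma=\frac{T}{\mu U_0},\qquad G=2\cot\theta .$$

A wave traveling with velocity $ce_1$ solves

$$
\begin{cases}
R\,(v-ce_1)\cdot\nabla v-\operatorname{div}S(v,P)=2e_1-Ge_n,\quad \operatorname{div}v=0 & \text{for }0<y<1+\eta(x),\\
S(v,P)N=\sigma\mathcal H(\eta)N&\text{on }y=1+\eta(x),\\
v=0&\text{on }y=0,
\end{cases}\tag{1.1}
$$

together with the kinematic condition

$$\mathcal K:=-(v-ce_1)\cdot N\,\big|_{y=1+\eta}=0.\tag{1.2}$$

Here $S(v,P)=\nabla v+\nabla v^{\mathsf T}-PI$, $N=(-\nabla\eta,1)$, and $\mathcal H(\eta)=\operatorname{div}\big(\nabla\eta/\sqrt{1+|\nabla\eta|^2}\big)$.

The flat *Nusselt flow* is

$$\eta=0,\qquad v=U(y)e_1,\quad U(y)=2y-y^2,\qquad P=G(1-y).$$

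It is unstable to long waves above the critical Reynolds number [4, 22]

$$R_c=\tfrac54\cot\theta=\tfrac58G .$$

Fix any integer $m\ge2$. A **solitary wave** is a solution of (1.1)–(1.2) with $\eta\not\equiv0$ and $\inf(1+\eta)>0$ that converges to the Nusselt flow in the following sense. The functions $\eta$, $v-U(y)e_1$ and $P-G(1-y)$ are $C^m$ up to the boundary, and their derivatives of orders $0,\dots,m$ lie in $L^3$ and tend to zero uniformly as $|x|\to\infty$.

### 1.2. Previous results

Solitary waves on falling films have been observed since the experiments of Kapitza and Kapitza [10]. Their theory has rested on model equations and computation; see [9]. It includes the long-wave models of Benney [5] and Topper–Kawahara [21], the pulses of Pumir–Manneville–Pomeau [17], and the localized three-dimensional pulses computed by Petviashvili–Tsvelodub [16] and Toh–Iwasaki–Kawahara [20]. Ogawa [15] proved the existence of pulses for a dissipatively perturbed KdV equation.

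For the Navier–Stokes system itself, the known results fall into two groups.

*Forced waves.* Leoni and Tice [13] constructed solitary traveling waves generated by a small applied force or surface stress. Koganemaru and Tice [11] extended this to inclined layers, and Stevenson and Tice [18] to stationary and slowly traveling waves in three dimensions. All these waves disappear when the forcing is removed. On a horizontal layer this is unavoidable, by the energy identity in [18, §1.2]. Banihashemi and Nguyen [2] obtained large periodic forced waves.

*Waves driven by gravity alone.* Stevenson and Tice [19] constructed two-dimensional bores in shallow layers with Navier slip. Abraham and Wheeler [1] constructed global branches of two-dimensional periodic waves; see also the Hopf bifurcation analysis in [14]. The bifurcation theorem of [1] excludes the degenerate speed $c=2$, which is the speed at which our waves appear.

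To my knowledge, no unforced solitary wave of (1.1)–(1.2) has previously been constructed in either dimension.

### 1.3. Results

Let $Q$ be the positive radial decaying solution of

$$Q-\Delta Q=Q^2\quad\text{on }\mathbb R^d .$$

It is a Schwartz function, and it is nondegenerate ([12]; see [7, Lemma 2.1]):

$$\ker_{H^2}(1-\Delta-2Q)=\operatorname{span}\{\partial_1Q,\dots,\partial_dQ\}.\tag{1.3}$$

For $d=1$ we have $Q(x)=\frac32\operatorname{sech}^2(x/2)$.

**Theorem A (vertical and nearly vertical walls).** *Let $d\in\{1,2\}$, $\sigma_0>0$ and $\beta\in(0,1)$. There is $\delta_0>0$ such that (1.1)–(1.2) has a solitary wave whenever*

$$\sigma\ge\sigma_0,\qquad 0<R\sigma\le\delta_0,\qquad dR_c\le\beta R .$$

*Its speed is $c=2+2\varepsilon^2$, where, uniformly as $R\sigma\to0$,*

$$\varepsilon^2=(1+o(1))\,\varepsilon_*^2,\qquad \varepsilon_*^2:=\frac{8}{5d}\,\frac{\|\nabla Q\|_{L^2}^2}{\|\Delta Q\|_{L^2}^2}\,\frac{R-dR_c}{\sigma},\tag{1.4}$$

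*and its profile satisfies*

$$\sup_x\big|\varepsilon^{-2}\eta(x)-Q(\varepsilon x)\big|=o(1).\tag{1.5}$$

On a vertical wall $R_c=0$. For a fixed liquid with $T>0$, we have $\sigma\to\infty$ and $R\sigma=\rho Th_0/\mu^2\to0$ as $h_0\to0$. The case $d=2$ therefore gives the following.

**Corollary.** *For every viscous liquid with positive surface tension, every sufficiently thin film on a vertical wall carries a fully localized three-dimensional solitary wave.*

In two dimensions we can treat every inclination, so the Reynolds number may be arbitrarily large.

**Theorem B (all inclinations).** *Let $d=1$ and $\theta\in(0,\pi/2)$. There are a real number $r_0(\theta)$ and a finite set $E_\theta\subset[0,\infty)$, empty for $\theta$ near $\pi/2$, with the following property. Let $\sigma\in[0,\infty)\setminus E_\theta$. For every sufficiently small $\varepsilon>0$ there is a Reynolds number*

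$$R=R_c+\big(\tfrac{25}{56}\sigma+r_0(\theta)+o(1)\big)\varepsilon^2$$

*at which (1.1)–(1.2) has a solitary wave of speed $c=2+2\varepsilon^2$. It satisfies (1.5) as $\varepsilon\to0$. The same holds if $\sigma\ge0$ is a continuous function of $R$ with $\sigma(R_c)\notin E_\theta$.*

The last sentence covers the case in which the liquid is fixed and only the film thickness varies. All these waves have small amplitude. We make no claim about their stability.

### 1.4. Method

We first solve (1.1) for a given small $\eta$, so that (1.2) becomes a scalar equation. In long-wave variables it is a perturbation of the traveling wave equation for KdV ($d=1$) or Zakharov–Kuznetsov ($d=2$). We write it as a fixed point problem, in the spirit of [8, 6]. Three difficulties arise.

First, the symbol of the linearization must not vanish at nonzero frequencies. We control it at every Reynolds number through an integral identity for the Orr–Sommerfeld equation.

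Second, on a vertical wall in three dimensions the symbol behaves near zero like $i\xi_1+\xi_2^4$. Its inverse is too singular for the usual Sobolev spaces, a difficulty related to the low-frequency degeneracy in [18]. We use three Fourier–Lebesgue spaces, with exponents $3/2$, $3$ and $\infty$, for terms of size $\varepsilon^2$, $\varepsilon^4$ and $\varepsilon^6$. Multiplication then gains smallness and integrability together.

Third, there is no reflection symmetry in $x_1$, so one solvability condition remains. It is the balance between instability and dissipation familiar from the model equations [20, 15]. We meet it by the intermediate value theorem.

We normalize the Fourier transform by $f=\int\hat f(\xi)e^{ix\cdot\xi}d\xi$, so that $\widehat{fg}=\hat f*\hat g$. We write $D=-i\nabla_x$, $k=|\xi|$, $\langle\xi\rangle=(1+k^2)^{1/2}$ and $\langle f,g\rangle=(2\pi)^d\int\hat f\,\overline{\hat g}$. When $d=1$, terms and conditions involving $x_2$ or $\xi_2$ are omitted.

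## 2. The linearized problem

Throughout, $2\le c\le4$, and $R,G$ lie in a bounded subset of $[0,\infty)$. For fields on the strip $\mathbb R^d\times\{0<z<1\}$ with $u|_{z=0}=0$, define

$$\mathcal L(u,p)=\Big(R\big[(U-c)\partial_1u+U'u_ne_1\big]-\operatorname{div}S(u,p),\ \ \operatorname{div}u,\ \ S(u,p)e_n|_{z=1}\Big).$$

The Nusselt stress vanishes at $y=1$, and $U''=-2$. Hence the linearizations of (1.1) and of $\mathcal K$ are

$$\mathcal L(u,p)=\big(0,\,0,\,2\eta e_1-(G\eta-\sigma\Delta\eta)e_n\big),\qquad \dot{\mathcal K}=(1-c)\partial_1\eta-u_n|_{z=1}.\tag{2.1}$$

### 2.1. Solvability at every Reynolds number

Let $\mathcal L_\xi$ be $\mathcal L$ with $\nabla_x$ replaced by $i\xi$. Put

$$\tau=iR\xi_1,\qquad \mathcal T\phi=(U-c)\phi'-U'\phi .$$

Suppose $\mathcal L_\xi(u,p)=(0,0,t)$ and let $\phi=-u_n$. Then $i\xi\cdot u_\parallel=\phi'$, and the tangential momentum equation gives $-k^2p=\phi'''-k^2\phi'-\tau\mathcal T\phi$. Eliminating $p$ yields the Orr–Sommerfeld problem

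$$
\begin{gathered}
(\partial_z^2-k^2)^2\phi=\tau\big[(\mathcal T\phi)'-k^2(U-c)\phi\big],\qquad \phi(0)=\phi'(0)=0,\\
\phi''+k^2\phi=\alpha_1,\qquad \phi'''-3k^2\phi'-\tau\mathcal T\phi=\alpha_2\qquad\text{at }z=1,
\end{gathered}\tag{2.2}
$$

with $(\alpha_1,\alpha_2)=(i\xi\cdot t_\parallel,\,k^2t_n)$.

**Lemma 2.1.** *For real $k$ and imaginary $\tau$, problem (2.2) is uniquely solvable for all $\alpha_1,\alpha_2\in\mathbb C$. Let $a$ and $b$ be the values of $\phi(1)$ for the data $(2,0)$ and $(0,-1)$ respectively. Then $a$ and $b$ are analytic in $(k^2,\tau,c)$, conjugating $\tau$ conjugates them, and $b\ne0$.*

*Proof.* Multiplying by $\bar\phi$ and integrating by parts gives

$$\int_0^1\big(|\phi''+k^2\phi|^2+4k^2|\phi'|^2\big)+\tau I=\alpha_1\bar\phi'(1)-\alpha_2\bar\phi(1),\tag{2.3}$$

where $I=\int_0^1\big[(U-c)(|\phi'|^2+k^2|\phi|^2)-U'\phi\bar\phi'\big]$. Since $U'(1)=0$, $\phi(0)=0$ and $U''=-2$,

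$$\operatorname{Re}I=-\int_0^1\big[(c-U)(|\phi'|^2+k^2|\phi|^2)+|\phi|^2\big].$$

As $c>U$, the left side of (2.3) vanishes only if $\phi=0$. For $\tau\neq0$ this follows by taking imaginary parts. For $\tau=0$ it follows from $\phi''+k^2\phi=0$ and the conditions at $z=0$.

This proves uniqueness, hence existence, and also $b\ne0$. The other assertions follow from uniqueness and the analytic dependence of linear ODEs on parameters. ∎

For functions of $z$ and integers $s\ge0$, put

$$|f|_{s,\xi}=\sum_{j\le s}\langle\xi\rangle^{s-j}\|\partial_z^jf\|_{L^2(0,1)} .$$

For $s\geq1$, the inequality $\|f\|_\infty^2\lesssim\|f\|_{L^2}\|f\|_{H^1}$ and the Leibniz rule give

$$\langle\xi\rangle^{s-1/2}\|f\|_\infty\lesssim|f|_{s,\xi},\qquad |fg|_{s,\xi+\xi'}\lesssim|f|_{s,\xi}\,|g|_{s,\xi'}.\tag{2.4}$$

**Lemma 2.2.** *The equation $\mathcal L_\xi(u,p)=(f,g,t)$ is uniquely solvable, and uniformly in $\xi,R,c$,*

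$$|u|_{m+2,\xi}+|p|_{m+1,\xi}\lesssim|f|_{m,\xi}+|g|_{m+1,\xi}+\langle\xi\rangle^{m+1/2}|t| .$$

*In these norms, $\mathcal L_\xi^{-1}$ is Lipschitz in $(R,c)$ uniformly in $\xi$, and differs from its value at $R=0$ by $O(R/\langle\xi\rangle)$.*

*Proof.* First let $R=0$. Korn's inequality $\|u\|_{H^1}\lesssim\|\nabla u+\nabla u^{\mathsf T}\|_{L^2}$ holds on the strip for fields vanishing at $z=0$ (see [3]). By Plancherel's theorem it holds at each frequency with the same constant.

The divergence has the right inverse

$$u_n(z)=\int_0^ze^{-k(z-z')}g(z')\,dz',\qquad u_\parallel=-i\xi u_n/k$$

(with $u_\parallel=0$ if $k=0$), which satisfies $|u|_{1,\xi}\lesssim\|g\|_{L^2}$. The standard variational theory of the Stokes system therefore gives a unique weak solution, with

$$|u|_{1,\xi}+\|p\|_{L^2}\lesssim\langle\xi\rangle^{-1}\|f\|_{L^2}+\|g\|_{L^2}+\langle\xi\rangle^{-1/2}|t| .$$

Multiply this by $\langle\xi\rangle^{m+1}$. The higher $z$-derivatives are then estimated successively from

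$$u_n'=g-i\xi\cdot u_\parallel,\qquad p'=f_n+u_n''-k^2u_n+g',\qquad u_\parallel''=k^2u_\parallel+i\xi(p-g)-f_\parallel .$$

The terms containing $R$ form a compact perturbation of norm $O(R/\langle\xi\rangle)$. If $\mathcal L_\xi(u,p)=0$, then $u_n=0$ by Lemma 2.1. Testing the momentum equation with $u$ and taking real parts gives $u=0$ by Korn's inequality, and then $p=0$. So $\mathcal L_\xi$ is invertible.

The inverse is uniformly bounded, by a Neumann series for large $\xi$ and by continuity for bounded $\xi$. The resolvent identity gives the last assertions. ∎

By (2.1) and (2.2), the linearization of $\mathcal K$ is $\Lambda(D)\eta$, where

$$\Lambda(\xi)=i\xi_1(1-c+a)+k^2(G+\sigma k^2)\,b.\tag{2.5}$$

Note that $\Lambda(-\xi)=\overline{\Lambda(\xi)}$ and that $\Lambda$ is even in $\xi_2$.

### 2.2. Expansions and resonances

For $\tau=0$, the solutions of (2.2) are combinations of $\sinh kz-kz\cosh kz$ and $z\sinh kz$. Solving for the two coefficients gives

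$$a^0=\frac1{\cosh^2k+k^2},\qquad b^0=\frac{\sinh2k-2k}{4k^3(\cosh^2k+k^2)}.\tag{2.6}$$

Lemma 2.2 and (2.4) show that

$$|\xi_1|\,|a-a^0|+k^2|b-b^0|\lesssim Rk^{-2}\qquad(k\ge1).\tag{2.7}$$

**Lemma 2.3.** *Near $k=\tau=0$ the Taylor coefficients of $a$ and $b$ are real, and*

$$a=1-2k^2+a_1\tau+a_2\tau^2+O(k^3+|\tau|^3),\qquad b=\tfrac13+b_1\tau+O(k^2+|\tau|^2).$$

*Here $a_1=\frac{5c}{12}-\frac3{10}$. At $c=2$,*

$$a_1=\tfrac8{15},\qquad a_2=\tfrac27,\qquad b_1=\tfrac5{28},\qquad\text{so that}\quad a_2=\tfrac85b_1.\tag{2.8}$$

*Proof.* The terms without $\tau$ come from (2.6). At $k=0$, problem (2.2) reads

$$\phi'''=\alpha_2+\tau\mathcal T\phi,\qquad \phi(0)=\phi'(0)=0,\qquad \phi''(1)=\alpha_1 .$$

Integration by parts gives $\phi(1)=\frac12\phi''(1)-\frac12\int_0^1U\phi'''$.

Put $J_j=-\frac12\int_0^1U\,\mathcal Tz^j$. Since $\mathcal Tz^2=2z^2-2cz$, we get $a_1=J_2=\frac{5c}{12}-\frac3{10}$. At $c=2$ we have $\mathcal Tz^j=-2jz^{j-1}+(2j-2)z^j-(j-2)z^{j+1}$, and so

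$$J_2=\tfrac8{15},\qquad J_3=\tfrac{37}{70},\qquad J_4=\tfrac{439}{840},\qquad J_5=\tfrac{29}{56}.$$

For the data $(2,0)$, the solution is $\phi=z^2+\tau\big(\frac23z^2-\frac16z^4+\frac1{30}z^5\big)+O(\tau^2)$. Hence $a_2=\frac23J_2-\frac16J_4+\frac1{30}J_5=\frac27$.

For the data $(0,-1)$, it is $\phi=\frac12z^2-\frac16z^3+O(\tau)$. Hence $b_1=\frac12J_2-\frac16J_3=\frac5{28}$. ∎

For $d=1$, $c=2$ and $R=R_c$, define

$$E_\theta=\{\sigma\ge0:\ \Lambda(k)=0\text{ for some }k>0\}.$$

**Lemma 2.4.** *The set $E_\theta$ is finite, and it is empty for $\theta$ near $\pi/2$.*

*Proof.* The function $Z(k)=(1-a)/(k^3b)$ is analytic on $(0,\infty)$ and independent of $\sigma$. By (2.5), $\Lambda(k)=0$ means $\sigma+Gk^{-2}=iZ(k)$. This forces $\operatorname{Re}Z(k)=0$, and each such $k$ gives at most one $\sigma$.

By (2.8), $1-a=2k^2-\frac85\tau b+O(k^3)$. Since $\tau$ is imaginary, $\operatorname{Re}Z=6/k+O(1)$ as $k\to0$. By (2.6) and (2.7), $Z\to2$ as $k\to\infty$. So the analytic function $\operatorname{Re}Z$ has finitely many zeros.

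Both limits are uniform for bounded $R$, and $Z>0$ everywhere when $R=0$. By continuity, $\operatorname{Re}Z$ has no zeros when $R_c$ is small. ∎

### 2.3. Two parameter regimes

From now on

$$c=2+2\varepsilon^2,\qquad \delta=(1+\sigma)\varepsilon,$$

with $\varepsilon>0$. We fix a constant $C_0$ and work in one of the following regimes.

* **(V)** $d\in\{1,2\}$, $\sigma\ge\sigma_0>0$, and $0\le R,G\le C_0\sigma\varepsilon^2$.
* **(I)** $d=1$, the angle $\theta<\pi/2$ is fixed, $R=R_c+r\varepsilon^2$ with $|r|\le C_0$, and $\sigma$ lies in a fixed compact subset of $[0,\infty)\setminus E_\theta$.

We always assume $\delta$ is sufficiently small. **All constants are uniform over the regime, and all limits are uniform limits as $\delta\to0$.**

Write $\xi=\varepsilon K$ and $\tilde\Lambda(K)=\varepsilon^{-3}\Lambda(\varepsilon K)$. In regime (I), the coefficient of $\xi^4$ in $\Lambda$ at $\varepsilon=0$ has the form $\sigma/3+\gamma$, which defines a real number $\gamma=\gamma(\theta)$. Set

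$$
\Gamma(K)=\begin{cases}
\varepsilon^{-1}\big(\frac G3|K|^2-\frac{8R}{15}K_1^2\big)+\frac{\sigma\varepsilon}3|K|^4&\text{in (V)},\\[3pt]
\varepsilon\big[-(\frac8{15}r+\frac56R_c)K^2+(\frac\sigma3+\gamma)K^4\big]&\text{in (I)}.
\end{cases}
$$

**Lemma 2.5.** *In both regimes,*

$$|\Lambda|\gtrsim|\xi_1|(\varepsilon^2+k^2)+(1+\sigma)k^4+G\xi_2^2\quad(k\le1),\qquad |\Lambda|\asymp(1+\sigma)k\quad(k\ge1),\tag{2.9}$$

$$|\operatorname{Re}\tilde\Lambda(K)|\lesssim\delta\,(|K|^2+|K|^4).\tag{2.10}$$

*Moreover, for each fixed $K$,*

$$\tilde\Lambda(K)\to-2iK_1(1+|K|^2),\qquad \operatorname{Re}\tilde\Lambda(K)=\Gamma(K)+o(\delta).\tag{2.11}$$

*Proof.* Let $k\le1$. Since $R\sigma$ is bounded, (2.5) and Lemma 2.3 give

$$\operatorname{Im}\Lambda=-\xi_1\big[2\varepsilon^2+2k^2+a_2R^2\xi_1^2-b_1RGk^2+O(k^4)\big].$$

We have $a_2R^2\xi_1^2-b_1RGk^2=O(\varepsilon^2k^2)$. In (V) this holds because $R,G\lesssim\delta\varepsilon$. In (I) it follows from (2.8) and $G=\frac85R_c$. Thus

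$$
\begin{aligned}
\operatorname{Im}\Lambda&=-2\xi_1(\varepsilon^2+k^2)\big(1+O(k^2)\big),\\
\operatorname{Re}\Lambda&=-R\xi_1^2\big(a_1+O(k^2)\big)+k^2(G+\sigma k^2)\big(\tfrac13+O(k^2)\big),
\end{aligned}\tag{2.12}
$$

where $a_1=\frac8{15}+\frac56\varepsilon^2$. In (I), $\operatorname{Re}\Lambda$ is even and analytic in $\xi$, and one more term of the expansion gives

$$\operatorname{Re}\Lambda=-\big(\tfrac8{15}r+\tfrac56R_c\big)\varepsilon^2\xi^2+\big(\tfrac\sigma3+\gamma\big)\xi^4+O\big(\xi^2(\varepsilon^2+\xi^2)^2\big).$$

These formulas prove (2.11), and they prove (2.10) for $k\le1$. For $k\ge1$, (2.6) and (2.7) give $|\Lambda|\lesssim(1+\sigma)k\le(1+\sigma)k^4$, which completes (2.10).

It remains to prove the lower bounds. In (V), let $\Lambda^0$ be (2.5) with $a^0,b^0$ in place of $a,b$. Its imaginary and real parts show that

$$|\Lambda^0|\asymp|\xi_1|(\varepsilon^2+k^2)+k^2(G+\sigma k^2)\quad(k\le1),\qquad|\Lambda^0|\gtrsim\sigma k\quad(k\ge1).$$

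For $k\le1$, using $R\lesssim\delta\varepsilon$ and $\varepsilon|\xi_1|\le\varepsilon^2+k^2$, we get

$$|\Lambda-\Lambda^0|\lesssim R\xi_1^2+Rk^2(G+\sigma k^2)\lesssim\delta|\Lambda^0| .$$

For $k\ge1$, the bound $|\Lambda-\Lambda^0|\lesssim\delta|\Lambda^0|$ follows from (2.7).

In (I), the lower bound for small $k$ follows from the first line of (2.12). For large $k$ it follows from $\Lambda/k\to\sigma/2\mp i(c-1)$ as $\xi\to\pm\infty$. On the remaining compact interval it follows from $\sigma\notin E_\theta$ and continuity. ∎

## 3. Exact reduction to the free surface

### 3.1. A graded scale of spaces

Let $(p_1,p_2,p_3)=(\frac32,3,\infty)$, so that $1/p_j=1-j/3$. For a function $f$ on $\mathbb R^d$ and real $s\ge0$, put $f_s(\xi)=\langle\xi\rangle^s|\hat f(\xi)|$. For a function on the strip and an integer $s\ge1$, put $f_s(\xi)=|\hat f(\xi,\cdot)|_{s,\xi}$. Let $\mathcal A_j^s$ be the Banach space with norm

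$$\|f\|_{j,s}=\varepsilon^{-2j}\big(\|f_s\|_{L^1}+\varepsilon^{dj/3}\|f_s\|_{L^{p_j}}\big).$$

We call $j$ the *level*. Hölder's inequality, Young's convolution inequality and (2.4) give

$$\|f\|_{j,s}\lesssim\varepsilon^2\|f\|_{j+1,s},\qquad \|fg\|_{i+j,s}\lesssim\|f\|_{i,s}\|g\|_{j,s}\quad(i+j\le3).\tag{3.1}$$

Estimates that hold frequency by frequency hold at every level, uniformly in $\varepsilon$. This applies to derivatives, traces, integration in $z$, multiplication by polynomials in $z$, and Lemma 2.2.

If $f\in\mathcal A_1^s$, its derivatives of order at most $s-1$ are continuous, lie in $L^3$, and tend to zero uniformly as $|x|\to\infty$. This follows from (2.4) and the Riemann–Lebesgue and Hausdorff–Young theorems.

Let $X$ be the space of real functions $\eta$ on $\mathbb R^d$, even in $x_2$, with finite norm

$$\|\eta\|_X=\|\eta\|_{1,0}+\|\omega(D)\eta\|_{2,0},\qquad 
\omega(\xi)=\begin{cases}k^2+\sigma k^3,&k\le1,\\(1+\sigma)k^{m+5/2},&k>1.\end{cases}$$

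Let $X_M$ be its closed ball of radius $M$. In this section, constants and the required smallness of $\delta$ may depend on $M$.

We classify quantities that depend on $\eta\in X_M$ as follows.

* $f\in\mathcal O_j^s$ means that $f:X_M\to\mathcal A_j^s$ is Lipschitz, uniformly over the regime, and $f(0)=0$. For $j=3$ we also require $\|f(\eta)\|_{3,s}\lesssim\|\eta\|_X^2$.
* $f\in\mathcal R^s$ means that $f$ is the sum of a *linear* member of $\mathcal O_2^s$ and a member of $\mathcal O_3^s$.

By (3.1), for each $s$,

$$\mathcal O_{j+1}\subset\varepsilon^2\mathcal O_j,\qquad\mathcal O_1\mathcal O_1\subset\mathcal O_2,\qquad\mathcal O_1\mathcal O_2\subset\mathcal O_3,\qquad\mathcal R\subset\mathcal O_2.\tag{3.2}$$

In particular, $\mathcal R$ is stable under multiplication by members of $\mathcal O_1$ and by polynomials in $z$. Also $\|fg\|_{1,s}\lesssim\varepsilon^2\|f\|_{1,s}\|g\|_{1,s}$. Hence a convergent power series without constant term, evaluated on members of $\mathcal O_1$, is again in $\mathcal O_1$.

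Let $\chi$ be the indicator function of $\{k\le1\}$, and split

$$\eta=\ell+\eta^\sharp,\qquad\ell=\chi(D)\eta .$$

The definition of $X$ gives $\eta\in\mathcal O_1^{m+5/2}$ and $(1+\sigma)\eta^\sharp\in\mathcal R^{m+5/2}$. It also gives, for every $s$,

$$\ell\in\mathcal O_1^s,\qquad\nabla^2\ell,\ \sigma\nabla\Delta\ell\in\mathcal R^s,\qquad\partial_i\ell\,\partial_j\ell\in\mathcal O_3^s.\tag{3.3}$$

For the last inclusion, use $2|\xi||\xi'|\le|\xi|^2+|\xi'|^2$ inside the convolution and then apply (3.1).

### 3.2. The reduced equation

Define

$$B(\xi)=\chi(\xi)\big(2i\xi_1-\kappa R\xi_1^2+\tfrac G2k^2\big),\qquad\kappa=\tfrac{5c}6-\tfrac9{10}.$$

**Proposition 3.1.** *For each $\eta\in X_M$ there is a solution $(v,P)$ of (1.1), with the regularity and decay required of a solitary wave, for which*

$$\mathcal K=\Lambda(D)\eta+B(D)(\eta^2)+|D|\mathcal N(\eta),\qquad\mathcal N\in\mathcal O_3^{m+5/2}.\tag{3.4}$$

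*The function $\mathcal N(\eta)$ is real and even in $x_2$. It depends continuously on $\eta$ and the parameters jointly.*

Continuity in the parameters is meaningful because, locally in $\varepsilon>0$ and $\sigma$, all our norms are equivalent to fixed ones.

*Proof.* **Step 1: an approximate solution.** We use the first two terms of Benney's expansion [5]. With $h=1+\ell$, define the following polynomials in $y$:

$$
\begin{aligned}
V_\parallel&=(2hy-y^2)\big(e_1-\tfrac G2\nabla h\big)+R\Big[\tfrac h6(y^4-4h^3y)-\tfrac c3(y^3-3h^2y)\Big]\partial_1h\;e_1,\\
V_n&=-\int_0^y\operatorname{div}_xV_\parallel\,dy',\qquad\qquad \Pi=G(h-y)-2(y+h)\partial_1h .
\end{aligned}
$$

Then $\operatorname{div}V=0$ and $V|_{y=0}=0$.

Let $\mathcal P_2$ denote any polynomial in $y$, $\ell$ and the derivatives of $\ell$, with bounded coefficients, in which every monomial contains at least two $x$-derivatives in total. We have $V_n=-y^2\partial_1h+\mathcal P_2$, and

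$$
\begin{aligned}
R(V-ce_1)\cdot\nabla V&=R(2hy^2-2cy)\partial_1h\,e_1+\mathcal P_2,\\
\Delta V&=-2e_1+G\nabla h+R(2hy^2-2cy)\partial_1h\,e_1-2\partial_1h\,e_n+\mathcal P_2,\\
\nabla\Pi&=G\nabla h-(G+2\partial_1h)e_n+\mathcal P_2 .
\end{aligned}
$$

So $(V,\Pi-\sigma\Delta\ell)$ satisfies the momentum equation with residual

$$\mathrm{Res}=-\sigma\nabla\Delta\ell+\mathcal P_2.\tag{3.5}$$

At $y=h$ we have $\partial_yV_\parallel=0$ and $\Pi=-4h\partial_1h=2\partial_yV_n+\mathcal P_2$. Therefore

$$S(V,\Pi)\,(-\nabla h,1)\big|_{y=h}=\mathcal P_2.\tag{3.6}$$

The flux of $V$ is

$$q_V:=\int_0^hV_\parallel\,dy=\tfrac23h^3e_1+R\big(\tfrac{5c}{12}h^4-\tfrac3{10}h^6\big)\partial_1h\,e_1-\tfrac G3h^3\nabla h .$$

Its terms of degree at least three in $\ell$ lie in $\mathcal O_3^s$ for every $s$. Its quadratic part is

$$q^{(2)}=2\ell^2e_1+\kappa R\,\partial_1(\ell^2)e_1-\tfrac G2\nabla(\ell^2).\tag{3.7}$$

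**Step 2: the exact solution.** Define $\zeta$ on the strip by

$$\hat\zeta=z\hat\ell+ze^{k(z-1)}\widehat{\eta^\sharp}.$$

For $k\ge1$ we have $|ze^{k(z-1)}|_{m+3,\xi}\lesssim k^{m+5/2}$, so $\zeta\in\mathcal O_1^{m+3}$. In particular $\|\nabla\zeta\|_\infty\lesssim\varepsilon^2$. Thus $\Phi(x,z)=(x,z+\zeta)$ is a diffeomorphism from the strip onto the fluid domain. Under $\Phi$ the gradient becomes

$$\nabla^\Phi=\nabla-\frac{\nabla\zeta}{1+\partial_z\zeta}\,\partial_z,\qquad\frac{\nabla\zeta}{1+\partial_z\zeta}\in\mathcal O_1^{m+2}.$$

We seek $v=V+u\circ\Phi^{-1}$ and $P=\Pi-\sigma\Delta\ell+p\circ\Phi^{-1}$, with $u|_{z=0}=0$. Then (1.1) becomes

$$
\begin{aligned}
R\big[(V\circ\Phi-ce_1+u)\cdot\nabla^\Phi u+u\cdot(\nabla V)\circ\Phi\big]-\operatorname{div}^\Phi S^\Phi(u,p)&=-\mathrm{Res}\circ\Phi,\\
\operatorname{div}^\Phi u&=0,\\
S^\Phi(u,p)N\big|_{z=1}&=\sigma(\mathcal H(\eta)-\Delta\ell)N-S(V,\Pi)N\big|_{y=1+\eta}.
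\end{aligned}\tag{3.8}
$$

Call the right side $\mathcal F(\eta)$. We claim that $\mathcal F\in\mathcal R^m\times\{0\}\times\mathcal R^{m+1/2}$. There are three terms to check.

* Each monomial of $\mathcal P_2$ contains either a derivative of $\ell$ of order at least two, or two first derivatives. So $\mathrm{Res}\circ\Phi\in\mathcal R^m$ by (3.2), (3.3) and (3.5).
* For the same reason, (3.6) lies in $\mathcal R^{m+1/2}$. It differs from $S(V,\Pi)N|_{y=1+\eta}$ by a polynomial in which every monomial contains $\eta^\sharp$ or $\nabla\eta^\sharp$. That polynomial also lies in $\mathcal R^{m+1/2}$.
* We have $\sigma(\mathcal H(\eta)-\Delta\ell)=\sigma\Delta\eta^\sharp+\sigma(\mathcal H(\eta)-\Delta\eta)$. The first term lies in $\mathcal R^{m+1/2}$. The second is a sum of products of $\sigma\nabla^2\eta$, two factors $\nabla\eta$, and an analytic function of $\nabla\eta$. Since $\sigma\nabla^2\eta\in\sigma\varepsilon^2\mathcal O_1^{m+1/2}$ and $\sigma\varepsilon^2\le1$, it lies in $\mathcal O_3^{m+1/2}$.

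With $W=(u,p)$, write (3.8) as

$$\mathcal LW=\mathcal F(\eta)+\mathcal G(\eta,W).$$

Each term of $\mathcal G$ is of one of two kinds. It is linear in $W$ with a coefficient in $\mathcal O_1$, or it is of the form $u\,\partial u$ with a coefficient that is a constant plus a member of $\mathcal O_1$. The differential orders do not exceed those in $\mathcal L$.

By (3.1), for $W$ in a bounded subset of $\mathcal A_2^{m+2}\times\mathcal A_2^{m+1}$, the map $\mathcal G$ is uniformly Lipschitz in $(\eta,W)$ with values in $\mathcal A_3^m\times\mathcal A_3^{m+1}\times\mathcal A_3^{m+1/2}$. Its norm there is at most $C(\|\eta\|_X+\|W\|)\|W\|$. Measured at level 2, its size and Lipschitz constant are therefore $O(\varepsilon^2)$.

By Lemma 2.2, $W\mapsto\mathcal L^{-1}(\mathcal F+\mathcal G)$ is a contraction on a fixed large ball at level 2. Its fixed point lies in $\mathcal O_2$. Substituting it back gives $\mathcal G\in\mathcal O_3$, and hence

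$$u\in\mathcal R^{m+2},\qquad p\in\mathcal R^{m+1}.$$

This solves (1.1) with the required regularity and decay. Uniqueness of the fixed point gives reality and symmetry under reflection in $x_2$. The maps $\mathcal F$, $\mathcal G$ and $\mathcal L^{-1}$ are continuous in the parameters, so the fixed point is too.

**Step 3: the kinematic condition.** We use two expressions for $\mathcal K$, one for low frequencies and one for high frequencies.

By incompressibility and the no-slip condition, $\mathcal K=\operatorname{div}_xq-c\partial_1\eta$, where

$$q=\int_0^{1+\eta}v_\parallel\,dy=q_V+\int_h^{h+\eta^\sharp}V_\parallel\,dy+\int_0^1u_\parallel(1+\partial_z\zeta)\,dz\ \in\ q_V+\mathcal R^0 .$$

On the other hand, $-V\cdot(-\nabla h,1)|_{y=h}=\operatorname{div}_xq_V$. Evaluating (1.2) directly therefore gives

$$\mathcal K\in\operatorname{div}_xq_V-c\partial_1\eta+\mathcal R^{m+3/2}.$$

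Consequently $\mathcal K-\operatorname{div}_xq^{(2)}$ is a linear function of $\eta$ plus the divergence of a member of $\mathcal O_3^0$. It is also a linear function of $\eta$ plus a member of $\mathcal O_3^{m+3/2}$.

Members of $\mathcal O_3$ vanish quadratically at $\eta=0$. So both linear functions equal the derivative of $\mathcal K$ at $\eta=0$. Differentiating (3.8) there shows that the first variation of $(V+u,\ \Pi-\sigma\Delta\ell+p)$ solves (2.1). By Lemma 2.2, the derivative of $\mathcal K$ is therefore $\Lambda(D)$.

Using the first representation for $k\le1$ and the second for $k>1$, we obtain

$$|D|^{-1}\big(\mathcal K-\Lambda(D)\eta-\operatorname{div}_xq^{(2)}\big)\in\mathcal O_3^{m+5/2}.$$

Finally, by (3.7),

$$\operatorname{div}_xq^{(2)}-B(D)(\eta^2)=\big(2\partial_1+\kappa R\partial_1^2-\tfrac G2\Delta\big)\Big[(1-\chi(D))(\ell^2)-\chi(D)\big(\eta^\sharp(\eta+\ell)\big)\Big].$$

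The bracket has Fourier support in $\{k\le2\}$. It lies in $\mathcal O_3$, because $\nabla^2(\ell^2)$ and $\eta^\sharp(\eta+\ell)$ do. So this term can be included in $|D|\mathcal N$. The symmetry and continuity of $\mathcal N$ follow from Step 2. ∎

## 4. Solving the reduced equation up to one scalar

Let $Y_j$ be the space of real functions $F$ on $\mathbb R^d$, even in $x_2$, with finite norm $\|\hat F\|_{L^1}+\|\hat F\|_{L^{p_j}}$. These spaces do not depend on the parameters, and multiplication is bounded from $Y_1\times Y_1$ to $Y_2$. The scaling

$$(\iota_jF)(x)=\varepsilon^{2j}F(\varepsilon x)$$

is an isometry from $Y_j$ into $\mathcal A_j^0$. With $w(K)=\varepsilon^{-2}\omega(\varepsilon K)\ge|K|^2$, we have

$$\|\iota_1A\|_X=\|A\|_{Y_1}+\|w(D)A\|_{Y_2}.$$

Define the following symbols, which we identify with their Fourier multipliers:

$$\tilde B(K)=\varepsilon^{-1}B(\varepsilon K),\qquad\mathcal M=-\tilde B/\tilde\Lambda,\qquad\mathcal M_0=(1+|K|^2)^{-1}.$$

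**Lemma 4.1.**

1. *We have $\|\iota_1\mathcal MF\|_X\lesssim\|F\|_{Y_2}$ and $\|\mathcal M-\mathcal M_0\|_{Y_2\to Y_1}\to0$. Moreover, $\langle K\rangle^2\mathcal M\to1$ boundedly and almost everywhere.*
2. *For real $f$, even in $x_2$, we have $\big\||D|\Lambda(D)^{-1}f\big\|_X\lesssim\varepsilon\|f\|_{3,m+5/2}$.*

*Proof.* (1) The symbol $B$ is supported in $\{k\le1\}$ and satisfies $|B|\lesssim|\xi_1|+G\xi_2^2\lesssim k$. By (2.9),

$$(\varepsilon^2+k^2+\sigma k^3)|B|\lesssim|\Lambda| .$$

This says that $(1+w)|\mathcal M|\lesssim1$, which proves the first bound.

By (2.11), $\mathcal M\to\mathcal M_0$ wherever $K_1\ne0$. Since $\langle K\rangle^{-2}\in L^{3/2}\cap L^3$, dominated convergence gives $\mathcal M\to\mathcal M_0$ in $L^{3/2}\cap L^3$. Hölder's inequality with $\hat F\in L^3$ then gives convergence in operator norm.

(2) If $f=\iota_3F$, then $|D|\Lambda(D)^{-1}f=\iota_1(e(D)F)$, where $e=\varepsilon^2|K|/\tilde\Lambda$. For $|K|\le1/\varepsilon$ we have

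$$|\tilde\Lambda|\gtrsim|K_1|+\delta|K|^4,\qquad w\le|K|^2+\delta|K|^3 .$$

Note also that $\varepsilon^2/\delta\le\varepsilon$. We consider three ranges.

For $|K|\le1$, we have $|e|\lesssim\varepsilon\nu$ and $w|e|\lesssim\varepsilon|K|^2\nu$, where $\nu=|K|/(|K_1|+|K|^4)$. Since $\hat F\in L^\infty$, it suffices to show that

$$\nu\in L^{3/2}(\{|K|\le1\}),\qquad|K|^2\nu\in L^3(\{|K|\le1\}).\tag{4.1}$$

If $d=1$, then $\nu\le1$. If $d=2$, then

$$\nu\le1+\frac{|K_2|}{|K_1|+K_2^4},\qquad|K|^2\nu\lesssim1+\frac{|K_2|^3}{|K_1|+K_2^4}.$$

Now $\int_{\mathbb R}(|K_1|+K_2^4)^{-p}dK_1=\frac2{p-1}|K_2|^{4-4p}$. So (4.1) reduces to the local integrability of $|K_2|^{-1/2}$ and $|K_2|$.

For $1\le|K|\le1/\varepsilon$, we have $(1+w)|e|\lesssim\varepsilon^2/\delta\le\varepsilon$.

For $|K|>1/\varepsilon$, (2.9) gives $(1+w)|e|\lesssim\varepsilon^2|\varepsilon K|^{m+5/2}$. This weight is included in the norm of $f$. ∎

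**Lemma 4.2.** *Let $Y_2^\perp=\{f\in Y_2:\langle f,\partial_1Q\rangle=0\}$. The map*

$$\mathcal J(f,\lambda)=f-2Q\,\mathcal M_0f-\lambda\,\partial_1Q$$

*is an isomorphism from $Y_2^\perp\times\mathbb R$ to $Y_2$.*

*Proof.* The Fourier transform of $Q\mathcal M_0f$ is $\int\hat f(K)\langle K\rangle^{-2}\hat Q(\cdot-K)\,dK$. The map $K\mapsto\langle K\rangle^{-2}\hat Q(\cdot-K)$ is continuous into $L^1\cap L^3$ and vanishes at infinity. Its range therefore has a compact closed absolutely convex hull. Hence $f\mapsto Q\mathcal M_0f$ is compact, and $\mathcal J$ is Fredholm of index zero.

Suppose $\mathcal J(f,\lambda)=0$. Then $\psi=\mathcal M_0f\in H^2$ solves $(1-\Delta-2Q)\psi=\lambda\partial_1Q$. Pairing with $\partial_1Q$ gives $\lambda=0$. By (1.3) and evenness in $x_2$, $\psi=t\,\partial_1Q$ for some real $t$. Finally $0=\langle f,\partial_1Q\rangle=t\|\partial_1Q\|_{H^1}^2$, so $f=0$. ∎

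**Proposition 4.3.** *There is a fixed $M$ such that, for all parameters in the regime with $\delta$ small, there are $\eta=\iota_1A\in X_M$ and $\lambda\in\mathbb R$ with*

$$\mathcal K=-\lambda\,B(D)\,\iota_2(\partial_1Q).\tag{4.2}$$

*The number $\lambda$ depends continuously on the parameters, and*

$$\|A-Q\|_{Y_1}+\|\Delta(A-Q)\|_{Y_2}\to0.\tag{4.3}$$

*Proof.* Let $\|F-Q^2\|_{Y_2}\le1$. By Lemma 4.1(1), we can fix $M$ so that $\|\iota_1\mathcal MF\|_X\le M-1$ for all such $F$. Consider the equation

$$\eta=\iota_1\mathcal MF-|D|\Lambda(D)^{-1}\mathcal N(\eta).\tag{4.4}$$

By Proposition 3.1 and Lemma 4.1(2), the last term has size and Lipschitz constant $O(\varepsilon)$ on $X_M$. So (4.4) has a unique solution $\eta=\iota_1A(F)$ in $X_M$.

The map $F\mapsto\iota_1(A(F)-\mathcal MF)\in X$ has size and Lipschitz constant $O(\varepsilon)$. By Lemma 4.1(1), the map $F\mapsto A(F)-\mathcal M_0F\in Y_1$ then has size and Lipschitz constant $o(1)$. The same is therefore true of

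$$\mathcal E(F):=A(F)^2-(\mathcal M_0F)^2\in Y_2 .$$

Substituting (4.4) into (3.4) gives $\mathcal K=B(D)\,\iota_2\big(A(F)^2-F\big)$. So it suffices to solve $F=A(F)^2+\lambda\partial_1Q$. Put $F=Q^2+f$ with $f\in Y_2^\perp$. Since $\mathcal M_0(Q^2)=Q$, this equation reads

$$(f,\lambda)=\mathcal J^{-1}\big[(\mathcal M_0f)^2+\mathcal E(Q^2+f)\big].\tag{4.5}$$

The right side is a contraction on a fixed small ball, and its fixed point is $o(1)$.

To prove (4.3), write

$$A-Q=(A-\mathcal MF)+\mathcal Mf+(\mathcal M-\mathcal M_0)(Q^2).$$

In the norms of (4.3), the first term is $O(\varepsilon)$ and the second is $o(1)$. The third is $o(1)$ by dominated convergence.

It remains to check continuity. The symbols $B/\Lambda$ and $k/\Lambda$ are continuous in the parameters at each $\xi\ne0$. By the bounds in the proof of Lemma 4.1 and dominated convergence, the corresponding operators into $X$ are strongly continuous. Dilations are strongly continuous on $Y_1$ and $Y_2$, and $\mathcal N$ is continuous. The fixed points of (4.4) and (4.5) lie in the interiors of their balls. By the uniform contraction principle they depend continuously on the parameters. ∎

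If $\lambda=0$, then $\mathcal K=0$, and Proposition 3.1 gives a solution of (1.1)–(1.2). By (4.3) it satisfies (1.5), so it is nontrivial and is a solitary wave. It remains to find parameters for which $\lambda$ vanishes.

## 5. The solvability condition

**Lemma 5.1.** *In both regimes,*

$$\big(2\|\partial_1Q\|_{L^2}^2+o(1)\big)\lambda=\langle\Gamma(D)Q,Q\rangle+\varepsilon\big\langle Q^2,(\kappa R\,\partial_1^2-\tfrac G2\Delta)Q\big\rangle+o(\delta).\tag{5.1}$$

*Proof.* Write $\mathcal N(\eta)=\iota_3\tilde{\mathcal N}$, so that $\tilde{\mathcal N}$ is bounded in $Y_3$. In scaled variables, (3.4) and (4.2) give

$$\tilde\Lambda(D)A+\tilde B(D)(A^2)+\lambda\tilde B(D)\partial_1Q+\varepsilon^2|D|\tilde{\mathcal N}=0.$$

We pair this with $A$ and take real parts. By (4.3) and Hölder's inequality,

$$\nabla A\to\nabla Q\ \text{ in }H^1,\qquad A^2\to Q^2\ \text{ in }L^2,\qquad \langle K\rangle\hat A\to\langle K\rangle\hat Q\ \text{ in }L^1\cap L^{3/2}.$$

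Since $|\tilde B|\lesssim|K|$, the last three pairings converge absolutely. Hence the first does too. We evaluate the four terms in turn.

By (2.10), (2.11) and dominated convergence, the first term is

$$(2\pi)^d\int\operatorname{Re}\tilde\Lambda\,|\hat A|^2=(2\pi)^d\int\operatorname{Re}\tilde\Lambda\,|\hat Q|^2+o(\delta)=\langle\Gamma(D)Q,Q\rangle+o(\delta).$$

In the second term, $\tilde B(D)=\chi(\varepsilon D)\big[2\partial_1+\varepsilon(\kappa R\partial_1^2-\frac G2\Delta)\big]$. We have $\langle A^2,\partial_1A\rangle=0$. Indeed, this holds for real Schwartz functions, and by Young's inequality the expression is continuous in the norm $\|\langle K\rangle\hat A\|_{L^{3/2}}$. So the contribution of $2\chi(\varepsilon D)\partial_1$ is at most

$$C\int_{|K|>1/\varepsilon}|K|\,|\widehat{A^2}|\,|\hat A|\ \lesssim\ \varepsilon\,\|\widehat{A^2}\|_{L^2(|K|>1/\varepsilon)}\,\|\Delta A\|_{L^2}=o(\varepsilon).$$

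The rest of the second term is $\varepsilon\langle Q^2,(\kappa R\partial_1^2-\frac G2\Delta)Q\rangle+o(\varepsilon)$.

The third term is $\lambda\big(-2\|\partial_1Q\|_{L^2}^2+o(1)\big)$. The fourth is $O(\varepsilon^2)$. Since $\varepsilon\le\delta$, (5.1) follows. ∎

**Proof of Theorem A.** Fix $R,G,\sigma$ as in the theorem, and let $\varepsilon$ range over $[\varepsilon_*/2,\,2\varepsilon_*]$. Since $dR_c\le\beta R$, we have

$$G\lesssim R\asymp\sigma\varepsilon^2,\qquad\delta\asymp\sigma\varepsilon\asymp\sqrt{R\sigma}.$$

So these parameters lie in regime (V), with $C_0$ depending only on $\beta$ and $d$, and $\delta$ is small if $\delta_0$ is small.

As $R,G\to0$, the second term on the right of (5.1) is $o(\delta)$. Because $Q$ is radial, $\|\partial_1Q\|_{L^2}^2=\|\nabla Q\|_{L^2}^2/d$. Using $G=\frac85R_c$, the right side of (5.1) becomes

$$\frac1\varepsilon\Big(\frac G3-\frac{8R}{15d}\Big)\|\nabla Q\|_{L^2}^2+\frac{\sigma\varepsilon}3\|\Delta Q\|_{L^2}^2+o(\delta)=\frac{\sigma\varepsilon}3\|\Delta Q\|_{L^2}^2\Big(1-\frac{\varepsilon_*^2}{\varepsilon^2}+o(1)\Big).$$

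Thus $\lambda<0$ at $\varepsilon=\varepsilon_*/2$ and $\lambda>0$ at $\varepsilon=2\varepsilon_*$. By continuity $\lambda$ has a zero in between, and every such zero satisfies $\varepsilon/\varepsilon_*\to1$. This gives a solitary wave satisfying (1.4) and (1.5). ∎

**Proof of Theorem B.** The assertions about $E_\theta$ are Lemma 2.4. For $Q=\frac32\operatorname{sech}^2(x/2)$,

$$\int(Q')^2=\tfrac65,\qquad\int(Q'')^2=\tfrac67,\qquad-\int Q^2Q''=\tfrac{72}{35}.$$

In regime (I), $\frac G2-\kappa R\to(\frac45-\frac{23}{30})R_c=\frac1{30}R_c$. So the right side of (5.1) equals

$$\varepsilon\Big[-\tfrac65\big(\tfrac8{15}r+\tfrac56R_c\big)+\tfrac67\big(\tfrac\sigma3+\gamma\big)+\tfrac{12}{175}R_c+o(1)\Big]=\tfrac{16}{25}\,\varepsilon\,\big(r_*-r+o(1)\big),$$

where

$$r_*=\tfrac{25}{56}\sigma+r_0(\theta),\qquad r_0(\theta)=\frac{150\gamma(\theta)-163R_c}{112}.$$

Choose $C_0>|r_*|+1$. For each small $\varepsilon$, the continuous function $r\mapsto\lambda$ has opposite signs at $r_*-1$ and $r_*+1$. It therefore has a zero, and that zero satisfies $r=r_*+o(1)$. This gives the required solitary wave.

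If $\sigma$ is a continuous function of $R$, then $\sigma(R_c+r\varepsilon^2)\to\sigma(R_c)$ uniformly for $|r|\le C_0$. Since $E_\theta$ is finite, these values stay in a compact subset of $[0,\infty)\setminus E_\theta$ for small $\varepsilon$. The same argument then applies, with $\sigma(R_c)$ in the definition of $r_*$. ∎

## References

1. D. Abraham, M. H. Wheeler, *Global bifurcation for steady viscous roll waves on an incline*, arXiv:2607.21142.
2. S. A. Banihashemi, H. Q. Nguyen, *On large periodic traveling wave solutions to the free boundary Stokes and Navier–Stokes equations*, arXiv:2601.14085.
3. J. T. Beale, *The initial value problem for the Navier–Stokes equations with a free surface*, Comm. Pure Appl. Math. 34 (1981).
4. T. B. Benjamin, *Wave formation in laminar flow down an inclined plane*, J. Fluid Mech. 2 (1957).
5. D. J. Benney, *Long waves on liquid films*, J. Math. and Phys. 45 (1966).
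6. B. Buffoni, M. D. Groves, E. Wahlén, *Fully localised three-dimensional gravity-capillary solitary waves on water of infinite depth*, J. Math. Fluid Mech. 24 (2022).
7. S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, *Spectra of linearized operators for NLS solitary waves*, SIAM J. Math. Anal. 39 (2007).
8. G. Friesecke, R. L. Pego, *Solitary waves on FPU lattices I*, Nonlinearity 12 (1999).
9. S. Kalliadasis, C. Ruyer-Quil, B. Scheid, M. G. Velarde, *Falling Liquid Films*, Springer, 2012.
10. P. L. Kapitza, S. P. Kapitza, *Wave flow of thin layers of a viscous fluid III*, Zh. Eksp. Teor. Fiz. 19 (1949).
11. J. Koganemaru, I. Tice, *Traveling wave solutions to the inclined or periodic free boundary incompressible Navier–Stokes equations*, arXiv:2207.07702.
12. M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Rational Mech. Anal. 105 (1989).
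13. G. Leoni, I. Tice, *Traveling wave solutions to the free boundary incompressible Navier–Stokes equations*, arXiv:1912.10091.
14. T. Nishida, Y. Teramoto, H. Yoshihara, *Hopf bifurcation in viscous incompressible flow down an inclined plane*, J. Math. Fluid Mech. 7 (2005).
15. T. Ogawa, *Travelling wave solutions to a perturbed Korteweg–de Vries equation*, Hiroshima Math. J. 24 (1994).
16. V. I. Petviashvili, O. Yu. Tsvelodub, *Horseshoe-shaped solitons on an inclined viscous liquid film*, Dokl. Akad. Nauk SSSR 238 (1978).
17. A. Pumir, P. Manneville, Y. Pomeau, *On solitary waves running down an inclined plane*, J. Fluid Mech. 135 (1983).
18. N. Stevenson, I. Tice, *Well-posedness of the stationary and slowly traveling wave problems for the free boundary incompressible Navier–Stokes equations*, arXiv:2306.15571.
19. N. Stevenson, I. Tice, *Gravity driven traveling bore wave solutions to the free boundary incompressible Navier–Stokes equations*, arXiv:2505.24562.
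20. S. Toh, H. Iwasaki, T. Kawahara, *Two-dimensionally localized pulses of a nonlinear equation with dissipation and dispersion*, Phys. Rev. A 40 (1989).
21. J. Topper, T. Kawahara, *Approximate equations for long nonlinear waves on a viscous fluid*, J. Phys. Soc. Japan 44 (1978).
22. C.-S. Yih, *Stability of liquid flow down an inclined plane*, Phys. Fluids 6 (1963).
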